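\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sb}{\mathbb S}
\newcommand{\II}{\mathbb I}
\newcommand{\Ab}{\mathbb A}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}

\title{Point vortex dynamics for the Gross--Pitaevskii equation\\ with ill-prepared initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

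\begin{document}
\maketitle

\begin{abstract}
We consider the incompressible limit of the two-dimensional Gross--Pitaevskii equation for data made of finitely many vortices and a sound wave of order one. The known derivations of the Kirchhoff point vortex law require the excess energy to vanish, which excludes such data. In a bounded simply connected domain, where the sound is trapped, we prove that the law holds as long as an averaged acoustic profile stays regular. For smooth sound in a generic domain this means up to the first collision. In the whole plane, for total degree zero, the law holds up to the first collision for every sound wave of finite energy. The main ingredient is a reduction to finitely many acoustic modes in the moving domain obtained by removing the vortex cores.
\end{abstract}

\section{Introduction}\label{s:intro}

Formal arguments showing that the quantized vortices of a superfluid move like the point vortices of an ideal fluid were given by Fetter \cite{Fe} and Neu \cite{Neu}. The first proofs are due to Colliander and Jerrard \cite{CJ} and to Lin and Xin \cite{LX}. Jerrard and Spirn \cite{JS2} made them quantitative, Bethuel, Jerrard and Smets \cite{BJS} treated infinite energy configurations in the plane, and del Pino, Juneman and Musso \cite{DJM} constructed multi-vortex solutions with a precise expansion.

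In these works the Kirchhoff law is obtained for \emph{well-prepared} data, whose energy exceeds the minimum required by the vortices by $o(1)$. For the parabolic flow this restriction can be removed thanks to dissipation, see \cite{BOS}. For the Schr\"odinger flow an excess of order one persists. It enters the limit as a defect measure \cite{LX}, which could exert a force on the vortices. The simplest way to create such an excess is to multiply the data by a fixed smooth phase factor, that is, to add sound. Lin and Xin described the sound on its own short time scale, on which the vortices are at rest, and the vortex-free regime is studied in \cite{BDS}. To our knowledge it has remained open whether the Kirchhoff law holds in the presence of sound.

For classical fluids the corresponding question is the low Mach number limit with \emph{ill-prepared} data. Schochet \cite{Sch} filtered the acoustic oscillations, Lions and Masmoudi \cite{LM} observed that their mean convective term is a gradient, and Masmoudi \cite{Ma} included them in a relative energy. Kreml, M\'acha, Ne\v casov\'a and Wr\'oblewska-Kami\'nska \cite{KMNW}, following Feireisl et al.\ \cite{FKNNS}, treated a viscous fluid in a domain with prescribed motion. They write the system as a forced acoustic equation and project it onto finitely many complete eigenspaces of the Neumann Laplacian, using only the gap that separates these from the rest of the spectrum. The projected equation then turns the critical terms into time derivatives multiplied by the Mach number.

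The purpose of this paper is to carry that idea over to superfluids and to prove the Kirchhoff law for ill-prepared data. Our moving domain is the complement of the vortex cores, so its motion is unknown. There is no viscosity to control the high modes, and we use a relative energy instead. The main new difficulty is that the force in the acoustic equation is unbounded. The stress of a vortex has size $|\log\ep|$, and the static estimates bound even its trace-free part only by $|\log\ep|^{1/2}$, see \cite{KS}. We remove the trace-free part in the cores by a solenoidal correction of the test function. We then show that the singular flow around the cores couples an acoustic mode only to modes of the same frequency.

We do not cover all data of bounded excess energy. For an excess carried by waves of vanishing wavelength we only obtain a stability estimate. In a resonant domain we say nothing after the acoustic profile loses regularity.

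The rest of Section \ref{s:intro} describes the primitive system and the data. Section \ref{s:target} contains the target system and the results. In Section \ref{s:low} we locate the vortices, derive uniform estimates and obtain an equation of motion with an undetermined convective term. This term is analysed in Section \ref{s:conv}. Section \ref{s:last} deals with generic domains and with the plane.

\subsection{Primitive system}

Unless stated otherwise, $\Omega\subset\R^2$ is a smooth, bounded, simply connected domain with outer normal $\nu$. We consider
\begin{equation}\label{GP}
i\partial_tu_\ep+\frac12\Delta u_\ep=\frac1{\ep^2}(|u_\ep|^2-1)u_\ep\ \text{ in }\Omega,\qquad \partial_\nu u_\ep=0\ \text{ on }\partial\Omega .
\end{equation}
The density fluctuation, the momentum, the stress and the energy are
\[
\sigma=\frac{|u|^2-1}{\ep},\quad j=\im(\bar u\nabla u),\quad
\TT=\re(\nabla u\otimes\nabla\bar u)+\frac{\sigma^2}2\II,\quad
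E_\ep(u;O)=\frac12\int_O\big(|\nabla u|^2+\sigma^2\big).
\]
We write $E_\ep(u)=E_\ep(u;\Omega)$ and often omit the index $\ep$. Note that $\operatorname{tr}\TT$ is twice the energy density. Throughout, $L=\log(1/\ep)$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The vorticity $\curl j=2\det\nabla u$ is measured in the flat norm
\[
\|\mu\|_\flat=\sup\{\mu(f):\ f|_{\partial\Omega}=0,\ \|\nabla f\|_{L^\infty}\le1\}.
\]

\subsection{Hypotheses}

Fix degrees $d_1,\dots,d_n\in\{\pm1\}$. A \emph{configuration} $a=(a_1,\dots,a_n)$ consists of distinct points of $\Omega$, and $|a-a'|=\max_l|a_l-a'_l|$. Set
\[
\mu_a=2\pi\sum_ld_l\delta_{a_l},\qquad \Delta\Psi_a=\mu_a,\quad \Psi_a|_{\partial\Omega}=0,\qquad v_a=\nabla^\perp\Psi_a .
\]
With $H_l(x,a)=\Psi_a(x)-d_l\log|x-a_l|$, the vortex velocities and the renormalized energy are
\begin{equation}\label{VW}
V_l(a)=\nabla_x^\perp H_l(a_l,a),\qquad W(a)=-\pi\sum_ld_lH_l(a_l,a),\qquad W_\ep(a)=n(\pi L+\gamma)+W(a).
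\end{equation}
Here $\gamma$ is the core constant of \cite{BBH}, the limit of $\min\{E_\ep(u;B_1):u(x)=x_1+ix_2\text{ on }\partial B_1\}-\pi L$. The symmetry of the Green function gives $\nabla_{a_l}W=-2\pi d_l\nabla_xH_l(a_l,a)$, so $\nabla W\cdot V=0$.

Let $0<\om_1^2\le\om_2^2\le\dots$ be the nonzero Neumann eigenvalues of $-\Delta$, with real orthonormal eigenfunctions $\phi_k$, and put $X_k=\nabla\phi_k/\om_k$. For complex sequences we write $(b,c)=\re\sum b_k\bar c_k$, $\|b\|_s^2=\sum\om_k^{2s}|b_k|^2$ and $\|b\|=\|b\|_0$. The corresponding spaces are $\ell^2_s$ and $\ell^2$. Each $b\in\ell^2$ defines a sound wave $Z_b=(\sigma_b,U_b)$,
\[
\sigma_b(\tau)=\sum_k\re(b_ke^{-i\om_k\tau})\phi_k,\qquad U_b(\tau)=\sum_k\im(b_ke^{-i\om_k\tau})X_k ,
\]
which solves
\begin{equation}\label{wave}
\partial_\tau\sigma_b+\Div U_b=0,\qquad \partial_\tau U_b+\nabla\sigma_b=0 .
\end{equation}
We have $\|Z_b(\tau)\|_{L^2}=\|b\|$ and, by elliptic regularity, $\|\nabla U_b(\tau)\|_{L^\infty}\le C\|b\|_3$. The filtered acoustic amplitudes of $u_\ep$ are
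\[
b^\ep_k(t)=e^{i\om_kt/\ep}\int_\Omega(\sigma_\ep\phi_k+i\,j_\ep\cdot X_k).
\]

We assume that for some configuration $a^0$ and some $b^0\in\ell^2$
\begin{gather}
\|\curl j_\ep(0)-\mu_{a^0}\|_\flat\to0,\qquad \int_\Omega\sigma_\ep(0)\to0,\qquad b_k^\ep(0)\to b^0_k\ \text{ for all }k,\label{H1}\\
D_0:=\limsup_{\ep\to0}\big(E_\ep(u_\ep(0))-W_\ep(a^0)\big)-\tfrac12\|b^0\|^2<\infty.\label{H2}
\end{gather}
We will see that $D_0\ge0$. Well-prepared data are those with $D_0=0$ and $b^0=0$. We are mainly interested in $D_0=0$ and $b^0\neq0$. The typical example is $(1+\ep\sigma^0)^{1/2}e^{i\psi^0}u_\ep^*$, where $u^*_\ep$ is well prepared, $|u_\ep^*|\le1$, and $(\sigma^0,\nabla\psi^0)=Z_{b^0}(0)$ with $b^0\in\ell^2_3$.

\subsection{Variational formulation of the primitive system}

We work with solutions $u_\ep\in C([0,\infty);H^2)\cap C^1([0,\infty);L^2)$. They exist for all $H^2$ data satisfying the boundary condition, by the argument of \cite{BG}. They conserve the energy and satisfy the balances of mass and momentum
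\begin{align}
\ddt\int_\Omega\sigma f&=\frac1\ep\int_\Omega j\cdot\nabla f,\label{mass}\\
\ddt\int_\Omega j\cdot X&=\frac1\ep\int_\Omega\sigma\Div X+\int_\Omega\TT:\nabla X-\frac\ep4\int_\Omega\sigma\,\Delta\Div X\label{mom}
\end{align}
for smooth $f$ and $X$ with $X\cdot\nu=\partial_\nu\Div X=0$ on $\partial\Omega$. Thus $\ep$ plays the role of the Mach number.

\section{Target system and main results}\label{s:target}

Let $\langle\cdot\rangle$ denote the mean value of an almost periodic function of $\tau$. Define
\begin{align*}
M_{km}(a)&=\int_\Omega(v_a\cdot\nabla X_k)\cdot X_m\ \text{ if }\om_k=\om_m,\qquad M_{km}(a)=0\ \text{ otherwise},\\
\CC(b,b',c)&=\Big\langle\int_\Omega\Big(U_b\otimes U_{b'}+\frac12\sigma_b\sigma_{b'}\II\Big):\nabla U_c\Big\rangle .
\end{align*}
The real matrix $M(a)$ is skew-symmetric, because $v_a$ is solenoidal and tangent to $\partial\Omega$. The form $\CC$ is symmetric in $b,b'$, and $|\CC(b,b',c)|\le C\|b\|\|b'\|\|c\|_3$. The target system is
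\begin{gather}
\dot a_l=V_l(a),\qquad l=1,\dots,n,\label{K}\\
(\dot B,c)=(M(a)B,c)+\CC(B,B,c)\quad\text{for all finitely supported }c.\label{A}
\end{gather}
Equation \eqref{K} is the Kirchhoff law. The vortices act on the sound, but the sound does not act on the vortices. We denote by $T_{\rm col}\in(0,\infty]$ the maximal existence time of \eqref{K} with $a(0)=a^0$.

\begin{Definition}
A solution $(a,B)$ of \eqref{K}--\eqref{A} on $[0,T]$, with $a(0)=a^0$ and $T<T_{\rm col}$, is \emph{regular} if $B\in L^\infty(0,T;\ell_3^2)\cap W^{1,\infty}(0,T;\ell^2)$. The domain $\Omega$ is \emph{non-resonant} if $\om_k+\om_l\ne\om_m$ for all $k,l,m\ge1$.
\end{Definition}

\begin{Theorem}\label{t:main}
Let $(a,B)$ be a regular solution on $[0,T]$. There are $c_0,C>0$ such that every family of solutions of \eqref{GP} satisfying \eqref{H1}, \eqref{H2} and $\EE_0:=D_0+\frac12\|b^0-B(0)\|^2\le c_0$ obeys
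\begin{equation}\label{stab}
\limsup_{\ep\to0}\sup_{t\in[0,T]}\|\curl j_\ep(t)-\mu_{a(t)}\|_\flat\le C\EE_0 .
\end{equation}
In particular, if $D_0=0$ and $B(0)=b^0$, then
\begin{equation}\label{law}
\sup_{t\in[0,T]}\|\curl j_\ep(t)-\mu_{a(t)}\|_\flat\to0 .
\end{equation}
In this case also $(\sigma_\ep(t),\,j_\ep(t)-v_{a(t)})-Z_{B(t)}(t/\ep)\to0$ in $L^1(\Omega)$, uniformly on $[0,T]$.
\end{Theorem}

\begin{Theorem}\label{t:generic}
Assume \eqref{H1} and $D_0=0$.
\begin{itemize}
\item[(i)] If $b^0\in\ell_3^2$, then \eqref{law} holds for all $T<T_{\rm col}$ with $T\|b^0\|_3\le c_\Omega$, where $c_\Omega>0$ depends only on $\Omega$.
\item[(ii)] If $\Omega$ is non-resonant and $b^0\in\ell^2_3$, then \eqref{law} holds for all $T<T_{\rm col}$. The same is true for every $b^0$ in a dense $G_\delta$ subset of $\ell^2$, which depends on $\Omega$, $a^0$ and the degrees.
\item[(iii)] The smooth embeddings of the closed unit disc into $\R^2$ with non-resonant image form a dense $G_\delta$ set in the $C^\infty$ topology.
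\end{itemize}
\end{Theorem}

For $\Omega=\R^2$ we take $\Psi_a=\sum d_l\log|x-a_l|$ in the definitions above. We consider the finite energy solutions with $\nabla^2u_\ep\in L^2$ provided by \cite{Ge}. They conserve the energy and satisfy \eqref{mass}--\eqref{mom} for compactly supported test functions.

\begin{Theorem}\label{t:plane}
Let $\Omega=\R^2$ and $\sum d_l=0$. Assume that $\curl j_\ep(0)\to\mu_{a^0}$ in the flat norm of every disc, that $(\sigma_\ep(0),j_\ep(0)-v_{a^0})$ converges in distributions to some $Z^0\in L^2(\R^2)$, and that
\[
E_\ep(u_\ep(0))\le W_\ep(a^0)+\tfrac12\|Z^0\|_{L^2}^2+o(1).
\]
Then \eqref{law} holds in the flat norm of every disc, for all $T<T_{\rm col}$.
\end{Theorem}

\section{Low Mach number limit}\label{s:low}

In this section we use only the first condition in \eqref{H1}, the bound $E_\ep(u_\ep(t);\Omega)\le\pi nL+C$, and \eqref{mom} for compactly supported solenoidal fields. The curve $a$ may be any $C^1$ curve of configurations on $[0,T]$ starting at $a^0$.

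\subsection{Position of the vortices}

We need two known static results. Part (i) below is \cite[Theorem 3]{JS2} for a fixed number of vortices. Part (ii) is the sharp lower bound for one vortex, see \cite{JS1,AP}. Our energy is the usual Ginzburg--Landau energy with parameter $\ep/\sqrt2$.

\begin{Lemma}\label{l:known}
{\rm(i)} Let $\mathcal K$ be a compact set of configurations and let $C_0,\varrho>0$. There are $\eta,C>0$ such that the following holds for small $\ep$. If $u\in H^1(\Omega)$, $E_\ep(u)\le\pi nL+C_0$ and $\|\curl j-\mu_{a'}\|_\flat\le\eta$ for some $a'\in\mathcal K$, then there is a configuration $a''$ with $|a''-a'|\le\varrho/2$ and $\|\curl j-\mu_{a''}\|_\flat\le C\ep L$.

{\rm(ii)} If $u_\ep\in H^1(B_1)$ and $\curl j_\ep\to\pm2\pi\delta_0$ in the flat norm of $B_1$, then $E_\ep(u_\ep;B_1)\ge\pi L+\gamma-o(1)$.
\end{Lemma}

Choose $\varrho>0$ such that, for each $t\le T$, the discs $B_{5\varrho}(a_l(t))$ are disjoint and lie in $\Omega$. Apply Lemma \ref{l:known} with $\mathcal K$ the closed $\varrho$-neighbourhood of $a([0,T])$. Let $T_\ep\le T$ be the largest time such that the continuous function
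\[
t\mapsto\min\{\|\curl j_\ep(t)-\mu_{a'}\|_\flat:\ |a'-a(t)|\le\varrho\}
\]
is at most $\eta$ on $[0,T_\ep]$. Until further notice all estimates are uniform in $t\in[0,T_\ep]$.

Take $\zeta\in C_c^\infty(B_{4\varrho})$ equal to one on $B_{3\varrho}$. For $i=1,2$ define
\[
\varphi_{l,i}(t,x)=-\frac{d_l}{2\pi}\nabla^\perp\big(x_i\,\zeta(x-a_l(t))\big),\qquad \xi^\ep_{l,i}(t)=\int_\Omega j_\ep\cdot\varphi_{l,i}.
\]
The curve $\xi^\ep$ is $C^1$. Since $\int j\cdot\nabla^\perp f=-\int f\curl j$ when $f|_{\partial\Omega}=0$, it differs by $O(\ep L)$ from the configuration $a''$ of Lemma \ref{l:known}. Hence $\xi^\ep(0)\to a^0$, $|\xi^\ep-a|\le2\varrho$ and
\begin{equation}\label{flat}
\|\curl j_\ep-\mu_{\xi^\ep}\|_\flat\le C\ep L .
\end{equation}
By the definition of $T_\ep$, for small $\ep$,
\begin{equation}\label{exit}
T_\ep<T\quad\Longrightarrow\quad|\xi^\ep(T_\ep)-a(T_\ep)|>\varrho .
\end{equation}

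\subsection{Uniform estimates}

Write $\xi=\xi^\ep(t)$ and put
\[
r=L^{-2}.
\]
As in \cite{JS2}, we cut out the cores along streamlines. Let $\Omega_\xi=\{|\Psi_\xi|<\log(1/r)\}$. Its complement in $\Omega$ consists of $n$ smooth holes $O_l$. The hole $O_l$ lies between two discs centred at $\xi_l$ with radii $r_l(1\pm Cr)$, where $r_l=r\exp(-d_lH_l(\xi_l,\xi))$.

Let $\Psi^r_\xi$ be the truncation of $\Psi_\xi$ at the levels $\pm\log(1/r)$, and let $v^r_\xi=\nabla^\perp\Psi_\xi^r=1_{\Omega_\xi}v_\xi$. Near $\partial O_l$ we have $|\nabla_\xi\Psi_\xi|\le C|\nabla_x\Psi_\xi|$, so the boundaries of the holes move at bounded speed with $\xi$. This gives the crude bounds
\begin{equation}\label{crude}
\|v_\xi^r\|_{L^\infty}\le Cr^{-1},\qquad\|v^r_\xi\|_{BV}\le Cr^{-2},\qquad\|v^r_\xi-v^r_{\xi'}\|_{L^1}\le Cr^{-2}|\xi-\xi'| .
\end{equation}

With the convention $j/|u|=0$ where $u=0$, define
\begin{gather*}
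w_\ep=1_{\Omega_\xi}\Big(\frac j{|u|}-v_\xi\Big),\qquad Z^\ep=(1_{\Omega_\xi}\sigma,\,w_\ep),\qquad \kappa_l=E_\ep(u;O_l)-\pi\log\frac{r_l}\ep-\gamma,\\
\Sb_\ep=w_\ep\otimes w_\ep+1_{\Omega_\xi}\Big(\nabla|u|\otimes\nabla|u|+\frac{\sigma^2}2\II\Big).
\end{gather*}
Since $\re(\nabla u\otimes\nabla\bar u)=\nabla|u|\otimes\nabla|u|+j\otimes j/|u|^2$ almost everywhere,
\begin{equation}\label{Tsplit}
1_{\Omega_\xi}\TT=v_\xi^r\otimes v_\xi^r+v_\xi^r\otimes w_\ep+w_\ep\otimes v_\xi^r+\Sb_\ep .
\end{equation}

\begin{Lemma}\label{l:energy}
We have $\kappa_l\ge-o(1)$ and
\begin{gather}
E_\ep(u)-W_\ep(\xi)=\sum_l\kappa_l+\frac12\|Z^\ep\|_{L^2}^2+\frac12\int_{\Omega_\xi}|\nabla|u||^2+o(1),\label{energy}\\
\|(\sigma,\,j-v_\xi)-Z^\ep\|_{L^1}\to0.\label{L1}
\end{gather}
In particular $\kappa_l$, $\|Z^\ep\|_{L^2}$, $\|\Sb_\ep\|_{L^1}$ and each $b_k^\ep$ are bounded.
\end{Lemma}

\begin{proof}
Rescale the disc of radius $r_l(1-Cr)$ about $\xi_l$ to $B_1$. The new parameter is of order $\ep/r\to0$, and \eqref{flat} becomes an error $O(\ep L/r)\to0$. So Lemma \ref{l:known}(ii), applied along an arbitrary sequence of times, gives $\kappa_l\ge-o(1)$.

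From $||u|-1|\le\ep|\sigma|$ we get
\begin{equation}\label{ju}
\|j-j/|u|\|_{L^1}\le\ep\|\sigma\|_{L^2}\|\nabla u\|_{L^2}\le C\ep L .
\end{equation}
Moreover $\int|v_\xi^r|^2=-\mu_\xi(\Psi^r_\xi)=2\pi n\log(1/r)$, and \eqref{flat} gives $\int v^r_\xi\cdot j=-\mu_\xi(\Psi_\xi^r)+O(\ep L/r)$. Thus $\int v_\xi^r\cdot w_\ep=o(1)$. We take the trace in \eqref{Tsplit} and use
\[
\sum_l\Big(\pi\log\frac{r_l}{\ep}+\gamma\Big)+\pi n\log\frac1r=W_\ep(\xi)
\]
to obtain \eqref{energy}. Finally, \eqref{L1} follows from \eqref{ju}, because the $L^1$ norms of $\sigma$, $j/|u|$ and $v_\xi$ on the holes are $O(rL^{1/2})$.
\end{proof}

\subsection{Equation of motion of the vortices}

The gradient of $\varphi_{l,i}$ is supported in an annulus at distance at least $\varrho$ from all vortices. We recall the classical identity
\[
\int_\Omega v_\xi\otimes v_\xi:\nabla\varphi_{l,i}=V_{l,i}(\xi).
\]
To see it, note that $v_\xi\otimes v_\xi-\frac12|v_\xi|^2\II$ is divergence free away from the vortices, and integrate by parts outside $B_s(\xi_l)$. On the circle, with outer normal $\mathbf n$, we have $v_\xi=d_l\mathbf n^\perp/s+V_l+O(s)$ and $\varphi_{l,i}=-d_le_i^\perp/(2\pi)$. As $s\to0$ the boundary term tends to $-2\pi d_lV_l^\perp\cdot\varphi_{l,i}(\xi_l)=V_{l,i}$.

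By \eqref{flat}, $\int j\cdot\partial_t\varphi_{l,i}=O(\ep L)$. Hence \eqref{mom} and \eqref{Tsplit} yield
\begin{equation}\label{motion}
\dot\xi^\ep_{l,i}=V_{l,i}(\xi^\ep)+\int_\Omega\big(v_{\xi^\ep}\otimes w_\ep+w_\ep\otimes v_{\xi^\ep}+\Sb_\ep\big):\nabla\varphi_{l,i}+o(1).
\end{equation}
In particular $|\dot\xi^\ep|\le C$. For ill-prepared data $\Sb_\ep$ does not tend to zero, and we have to identify its contribution.

\section{Limit in the convective term}\label{s:conv}

\subsection{Acoustic equation}

For finitely supported $c$ we have $(b^\ep(t),c)=\int(\sigma,j)\cdot Z_c(t/\ep)$. So \eqref{wave}, \eqref{mass} and \eqref{mom} give
\begin{equation}\label{ac}
\ddt(b^\ep,c)=\int_\Omega\TT:\nabla U_c(t/\ep)+o(1).
\end{equation}
The right-hand side has size $L$. We adapt the test field to the moving holes as follows.

Fix $\chi\in C_c^\infty(\R^2)$ such that $\chi((x-\xi_l)/r)=1$ near $O_l$. Given a smooth gradient field $X$, let $A_l$ be the trace-free part of $\nabla X(\xi_l)$, and let $q_l$ be the quadratic form with $\nabla^\perp q_l(x)=A_lx$. Put
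\[
y=\sum_l\chi\Big(\frac{x-\xi_l}r\Big)q_l(x-\xi_l),\qquad\widetilde X=X-\nabla^\perp y .
\]
The map $X\mapsto\widetilde X$ is linear, and $\widetilde X=X$ outside discs of radius $Cr$. Furthermore
\begin{equation}\label{tilde}
\|\nabla\widetilde X\|_{L^\infty}\le C\|\nabla X\|_{L^\infty},\qquad\nabla\widetilde X=\tfrac12\Div X(\xi_l)\,\II+O(r)\ \text{ in }O_l ,
\end{equation}
and the first derivatives of $\nabla\widetilde X$ with respect to $x$ and $\xi$ are $O(1/r)$.

\subsection{Reduction to a finite number of modes}

\begin{Proposition}\label{p:modes}
Let $c$ be finitely supported and let $\theta_k(\tau)=\im(c_ke^{-i\om_k\tau})$. Uniformly for $0\le t_1\le t_2\le T_\ep$,
\begin{equation}\label{modes}
\big[(b^\ep,c)\big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\int_\Omega\Sb_\ep:\nabla\widetilde U_c+\sum_l\kappa_l\Div U_c(\xi^\ep_l)+2\sum_{k,m}M_{km}(\xi^\ep)\,\theta_k\int_\Omega j\cdot X_m\Big)\dt+o(1),
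\end{equation}
where $U_c$ and $\theta_k$ are evaluated at $\tau=t/\ep$.
\end{Proposition}

\begin{proof}
By linearity we may assume $U_c=\theta X$, where $X=X_k$, $\om=\om_k$ and $\theta''=-\om^2\theta$. Call $F_\ep(t)$ \emph{negligible} if $\int_{t_1}^{t_2}\theta(t/\ep)F_\ep\dt\to0$ uniformly in $t_1,t_2$. Call it \emph{slow} if its supremum and its Lipschitz constant are bounded by a power of $L$. One integration by parts shows that slow functions are negligible. We split
\[
\int_\Omega\TT:\nabla X=\int_\Omega\TT:\nabla\nabla^\perp y+\sum_l\int_{O_l}\TT:\nabla\widetilde X+\int_{\Omega_\xi}\TT:\nabla\widetilde X .
\]

\emph{Step 1: the correction.} By \eqref{mom},
\[
\int_\Omega\TT:\nabla\nabla^\perp y=\ddt\int_\Omega j\cdot\nabla^\perp y-\int_\Omega j\cdot\nabla^\perp\partial_ty .
\]
Both $y$ and $\partial_ty$ vanish at every $\xi_l$. Also $|\nabla y|\le Cr$ and, since $\dot\xi^\ep$ is bounded, $|\nabla\partial_ty|\le C$. So \eqref{flat} gives
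\[
\Big|\int_\Omega j\cdot\nabla^\perp y\Big|\le C\ep Lr=\frac{C\ep}L,\qquad\Big|\int_\Omega j\cdot\nabla^\perp\partial_ty\Big|\le C\ep L .
\]
An integration by parts against $\theta(t/\ep)$ costs a factor $1/\ep$ in the first term and leaves $O(1/L)$. Hence the correction is negligible.

\emph{Step 2: the holes.} By \eqref{tilde} and the formula for $\operatorname{tr}\TT$,
\[
\int_{O_l}\TT:\nabla\widetilde X=\Big(\kappa_l+\pi\log\frac{r_l}\ep+\gamma\Big)\Div X(\xi_l)+O(rL).
\]
This equals $\kappa_l\Div X(\xi_l)$ up to a slow function and $o(1)$.

\emph{Step 3: the moving domain.} We insert \eqref{Tsplit}. The term with $\Sb_\ep$ appears in \eqref{modes}. The term $\int v^r_\xi\otimes v^r_\xi:\nabla\widetilde X$ is slow by \eqref{crude}. There remains
\[
\int_\Omega g\cdot w_\ep=\int_\Omega g\cdot\Big(\frac j{|u|}-v^r_\xi\Big),\qquad g=(\nabla\widetilde X+\nabla\widetilde X^T)v_\xi^r .
\]
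The field $g$ also satisfies the bounds \eqref{crude}. Set it to zero within distance $2r^4$ of $\partial\Omega$, mollify at scale $r^4$, and call the result $g^\sharp\in C_c^\infty(\Omega)$. Then $\|g-g^\sharp\|_{L^1}\le Cr^2$, and therefore $\|g-g^\sharp\|_{L^2}\le Cr^{1/2}=C/L$. As a function of $t$ with values in any fixed $C^N(\overline\Omega)$, the field $g^\sharp$ is slow. Since $\|j/|u|-v_\xi^r\|_{L^2}\le CL^{1/2}$, we infer from \eqref{ju} that
\[
\int_\Omega g\cdot w_\ep=\int_\Omega g^\sharp\cdot j-\int_\Omega g^\sharp\cdot v_\xi^r+o(1).
\]
The last integral is slow.

We now take the Helmholtz decomposition of $g^\sharp$ and separate the eigenspace of $\om^2$:
\[
g^\sharp=\nabla^\perp\psi+\sum_{\om_m=\om}\Big(\int_\Omega g^\sharp\cdot X_m\Big)X_m+\nabla p .
\]
Here $\psi=\partial_\nu p=0$ on $\partial\Omega$, and $p$ is orthogonal to the constants and to that eigenspace. By elliptic regularity $\psi$ and $p$ are slow in every $C^N$. By \eqref{flat}, $\int j\cdot\nabla^\perp\psi=-\mu_\xi(\psi)+o(1)$, which is negligible. Since $g^\sharp-2v_\xi\cdot\nabla X\to0$ in $L^1$, we have $\int g^\sharp\cdot X_m=2M_{km}(\xi)+o(1)$. This produces the last term in \eqref{modes}.

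It remains to show that $\int j\cdot\nabla p$ is negligible. The eigenvalue $\om^2$ is isolated, so the problem $(\Delta+\om^2)f=p$, $\partial_\nu f=0$, has a unique solution orthogonal to the eigenspace, and $f$ is slow in every $C^N$. Moreover $\partial_\nu\Delta f=0$, so $\nabla f$ is admissible in \eqref{mom}. From \eqref{mass} and \eqref{mom} we get
\[
\ep\ddt\Big(\theta(t/\ep)\int_\Omega\sigma\Delta f-\theta'(t/\ep)\int_\Omega j\cdot\nabla f\Big)=\theta(t/\ep)\int_\Omega j\cdot\nabla p+O(\ep L^C).
\]
Integration in time finishes the proof.
\end{proof}

\subsection{Limit of the quadratic terms}

Extend $\xi^\ep$ and $b^\ep$ as constants beyond $T_\ep$. The integrand in \eqref{modes} is bounded. By the Arzel\`a--Ascoli theorem, every sequence $\ep\to0$ has a subsequence along which
\[
T_\ep\to T_0,\qquad E_\ep(u_\ep)-W_\ep(a^0)\to e_0,\qquad\xi^\ep\to\xi,\qquad b_k^\ep\to b_k\ \text{ for all }k .
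\]
The last two limits are uniform in time, and $\xi$ and $b_k$ are Lipschitz. From now on $\xi$ denotes this limit. Set
\[
D(t)=e_0+W(a^0)-W(\xi(t))-\tfrac12\|b(t)\|^2 .
\]
This is the energy that belongs neither to the vortices nor to any fixed acoustic mode.

Fix $t<T_0$ or $t=0$. Lemma \ref{l:energy} and Bessel's inequality show that $\|b(t)\|\le C$. We claim that
\begin{equation}\label{weak}
Y^\ep(t):=Z^\ep(t)-Z_{b(t)}(t/\ep)\rightharpoonup0\quad\text{in }L^2(\Omega).
\end{equation}
It suffices to test against $(1,0)$, $(\phi_k,0)$, $(0,X_k)$ and $(0,\nabla^\perp f)$ with $f\in C_c^\infty(\Omega)$, because these span a dense subspace. For them the claim follows from \eqref{L1}, conservation of mass, the definition of $b^\ep_k$ and \eqref{flat}.

The orbit $\{Z_{b(t)}(\tau):\tau\in\R\}$ is precompact in $L^2$, so $Y^\ep(t)$ is asymptotically orthogonal to it. Thus \eqref{energy} becomes
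\begin{equation}\label{defect}
\sum_l|\kappa_l|+\frac12\|Y^\ep(t)\|_{L^2}^2+\frac12\int_{\Omega_{\xi^\ep}}|\nabla|u||^2\to D(t).
\end{equation}
In particular $D(t)\ge0$ and $0\le D(0)\le D_0$.

\begin{Proposition}\label{p:limit}
For almost every $t\in(0,T_0)$ and all finitely supported $c$,
\begin{gather}
|\dot\xi-V(\xi)|\le CD,\label{lim1}\\
\Big|\ddt(b,c)-(M(\xi)b,c)-\CC(b,b,c)\Big|\le C\|c\|_3D .\label{lim2}
\end{gather}
The constant depends only on $\Omega$, the degrees and the curve $a$.
\end{Proposition}

\begin{proof}
Let $\Ab(t,\tau,x)$ be a matrix-valued trigonometric polynomial in $\tau$ with continuous coefficients. Let $\Ab_\ep(t,x)$ satisfy $|\Ab_\ep|\le K$ and, for each $t$, coincide with $\Ab(t,t/\ep,x)$ outside a set of measure $o(1)$. Put $\Sb_b=U_b\otimes U_b+\frac12\sigma_b^2\II$. We claim that for $t_1<t_2<T_0$
\begin{equation}\label{quad}
\limsup_{\ep\to0}\Big|\int_{t_1}^{t_2}\Big(\int_\Omega\Sb_\ep:\Ab_\ep-\Big\langle\int_\Omega\Sb_b:\Ab\Big\rangle\Big)\dt\Big|\le CK\int_{t_1}^{t_2}D\dt .
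\end{equation}
Indeed, substitute $Z^\ep=Z_b(t/\ep)+Y^\ep$ in $\Sb_\ep$. For each $t$ the terms linear in $Y^\ep$ tend to zero, by \eqref{weak} and the precompactness of the orbit. The terms quadratic in $Y^\ep$ or $\nabla|u|$ are at most $CKD(t)+o(1)$ by \eqref{defect}. All these terms are uniformly bounded, so dominated convergence applies. What remains is $\int(\Sb_b:\Ab)|_{\tau=t/\ep}+o(1)$. Truncating $b$ to its first $N$ entries changes this by an amount that tends to zero in $L^1(t_1,t_2)$ as $N\to\infty$, uniformly in $\ep$. For the truncated expression, the Riemann--Lebesgue lemma gives convergence to the mean value. This proves \eqref{quad}.

Apply \eqref{quad} in \eqref{modes} with $\Ab=\nabla U_c$ and $\Ab_\ep=\nabla\widetilde U_c$. By \eqref{tilde} we can take $K=C\|c\|_3$. The terms with $\kappa_l$ are controlled by \eqref{defect}. Finally, $\int j\cdot X_m=\im(b_m^\ep e^{-i\om_mt/\ep})$, and $\langle2\theta_k\im(b_me^{-i\om_m\tau})\rangle=\re(b_m\bar c_k)$ when $\om_k=\om_m$. We obtain \eqref{lim2} in integrated form. Its pointwise form holds for a countable dense set of $c$, and hence for all finitely supported $c$.

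We turn to \eqref{motion}. The terms linear in $w_\ep$ tend to zero after integration in time, by \eqref{weak} and $\langle U_b\rangle=0$. If $b$ has finitely many modes, then \eqref{wave} gives the identity used in \cite{LM,KMNW},
\[
\Div(U_b\otimes U_b)=\tfrac12\nabla\big(|U_b|^2-\sigma_b^2\big)-\partial_\tau(\sigma_bU_b).
\]
Since $\varphi_{l,i}$ is solenoidal and compactly supported, it follows that $\langle\int\Sb_b:\nabla\varphi_{l,i}\rangle=0$. By continuity this holds for all $b\in\ell^2$. Now \eqref{quad} yields \eqref{lim1}.
\end{proof}

\subsection{Properties of the target system}

\begin{Lemma}\label{l:target}
{\rm(i)} For $a,\xi$ in a compact set of configurations,
\[
\|M(a)B\|\le C\|B\|_3,\qquad\|(M(\xi)-M(a))B\|\le C|\xi-a|^{1/2}\|B\|_3 .
\]
{\rm(ii)} We have $\CC(b,b',c)=-\frac32\langle\int_\Omega\sigma_b\sigma_{b'}\partial_\tau\sigma_c\rangle$. Consequently $\CC(B,B,c)=-2\CC(B,c,B)$ and $\CC(B,B,B)=0$ for $B,c\in\ell^2_3$.

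\noindent{\rm(iii)} Let $B^0\in\ell_3^2$ and $T<T_{\rm col}$. If $T\|B^0\|_3\le c_\Omega$, or if $\Omega$ is non-resonant, then there is a regular solution on $[0,T]$ with $B(0)=B^0$.
\end{Lemma}

\begin{proof}
(i) Let $X,X'$ be unit vectors in the span of the $X_m$ with $\om_m=\om$. Elliptic regularity and interpolation give $\|\nabla X\|_{L^4}\le C\om^{3/2}$ and $\|X'\|_{L^\infty}\le C\om$. The explicit singularity of $v_a$ gives $\|v_a\|_{L^{4/3}}\le C$ and $\|v_\xi-v_a\|_{L^{4/3}}\le C|\xi-a|^{1/2}$. So the corresponding blocks of $M(a)$ and $M(\xi)-M(a)$ have norms at most $C\om^{5/2}$ and $C\om^{5/2}|\xi-a|^{1/2}$.

(ii) By linearity and density it suffices to consider three complex waves
\[
\sigma_p=f_pe^{-i\lambda_p\tau},\qquad U_p=\frac{\nabla f_p}{i\lambda_p}e^{-i\lambda_p\tau},\qquad p=1,2,3,
\]
where $f_p$ is a Neumann eigenfunction with eigenvalue $\lambda_p^2>0$. Both sides vanish unless $\lambda_1+\lambda_2+\lambda_3=0$. Put $I=\int f_1f_2f_3$ and $I_3=\int\nabla f_1\otimes\nabla f_2:\nabla^2f_3$, and define $I_1,I_2$ cyclically. Green's formula gives
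\[
I_2+I_3=\lambda_1^2\int_\Omega f_1\nabla f_2\cdot\nabla f_3=\tfrac12\lambda_1^2(\lambda_2^2+\lambda_3^2-\lambda_1^2)I .
\]
From this and its cyclic versions, $I_3=\frac14\big(\lambda_3^4-(\lambda_1^2-\lambda_2^2)^2\big)I=\lambda_1\lambda_2\lambda_3^2I$. Therefore
\[
\int_\Omega U_1\otimes U_2:\nabla U_3=i\lambda_3I=\int_\Omega\sigma_1\sigma_2\Div U_3=-\int_\Omega\sigma_1\sigma_2\partial_\tau\sigma_3 .
\]
This proves the formula. Its consequences follow by integration by parts in $\tau$.

(iii) We use Galerkin approximations on finitely many complete eigenspaces. The matrix $M$ is skew-symmetric on each eigenspace, so it does not change $\|B\|_3$. By (ii) and integration by parts in $\tau$,
\[
\frac12\ddt\|B\|_3^2=\frac32\Big\langle\int_\Omega\partial_\tau^4(\sigma_B^2)\,\partial_\tau^3\sigma_B\Big\rangle=\frac{21}2\Big\langle\int_\Omega\partial_\tau\sigma_B\,(\partial_\tau^3\sigma_B)^2\Big\rangle\le C_\Omega\|B\|_3^3 .
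\]
If $\Omega$ is non-resonant, then $\CC=0$ and $\|B\|_3$ is constant. In both cases the approximations are bounded in $L^\infty(0,T;\ell_3^2)$. By (i) and (ii) their time derivatives are bounded in $\ell^2$. A subsequence thus converges in $C([0,T];\ell^2)$ to a regular solution.
\end{proof}

\subsection{Conclusion of the proof}

Let $(a,B)$ be as in Theorem \ref{t:main}. By Lemma \ref{l:target},
\[
(\dot B,c)=(M(a)B,c)-2\CC(B,c,B)\quad\text{for all }c\in\ell^2,
\]
and $\|B\|$ is constant. Consider the relative energy
\[
\EE=D+\tfrac12\|b-B\|^2=e_0+W(a^0)-W(\xi)-(b,B)+\tfrac12\|B\|^2,\qquad\EE(0)\le\EE_0 .
\]
Since $\nabla W\cdot V=0$, inequality \eqref{lim1} gives $|\ddt W(\xi)|\le CD$.

Next apply \eqref{lim2} with $c$ a truncation of $B(t)$, integrate in time and remove the truncation. We find that $(b,B)$ is Lipschitz and that
\begin{align*}
\ddt(b,B)&=\big(b,(M(a)-M(\xi))B\big)+\CC(b,b,B)-2\CC(B,b,B)+O(D)\\
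&=\big(b-B,(M(a)-M(\xi))B\big)+\CC(b-B,b-B,B)+O(D).
\end{align*}
By Lemma \ref{l:target}(i) the right-hand side is $O(\EE+|\xi-a|)$. Together with \eqref{lim1} and \eqref{K}, this gives
\[
\ddt\big(\EE+|\xi-a|\big)\le C\big(\EE+|\xi-a|\big).
\]
Hence $\EE+|\xi-a|\le C\EE_0$ on $[0,T_0)$. By continuity $|\xi(T_0)-a(T_0)|\le C\EE_0$, which is also true if $T_0=0$.

Choose $c_0$ with $Cc_0<\varrho$. Since $\xi^\ep(T_\ep)\to\xi(T_0)$, property \eqref{exit} forces $T_\ep=T$ for all small $\ep$ in the subsequence. The original sequence was arbitrary, so \eqref{stab} follows from \eqref{flat}.

If $\EE_0=0$, then $\xi=a$ and $b=B$. By \eqref{energy}, $\|Z^\ep\|_{L^2}^2\le\|B\|^2+o(1)$. Each $b_k^\ep$ converges uniformly and $B$ is bounded in $\ell_3^2$, so $\int Z^\ep\cdot Z_B(t/\ep)\to\|B\|^2$ uniformly in $t$. Thus $Z^\ep-Z_B(t/\ep)\to0$ in $L^2$ uniformly, and \eqref{L1} gives the last assertion. This proves Theorem \ref{t:main}. \qed

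\section{Generic domains and the whole plane}\label{s:last}

\subsection{Proof of Theorem \ref{t:generic}}

Part (i) and the first assertion of (ii) follow from Theorem \ref{t:main} and Lemma \ref{l:target}(iii).

For the second assertion of (ii), take $T^N\uparrow T_{\rm col}$. By \eqref{stab}, each point of $\ell_3^2$ has an open neighbourhood in $\ell^2$ such that, for $b^0$ in it and $D_0=0$, the left-hand side of \eqref{stab} on $[0,T^N]$ is at most $1/N$. The union of these neighbourhoods is open and dense. The intersection over $N$ is the required set.

We turn to (iii). For related generic properties of Dirichlet eigenvalues see \cite{PS}. The embeddings form an open subset of a Fr\'echet space, and each $\om_k$ depends continuously on them. By Baire's theorem it suffices to show that a relation $\om_k+\om_l=\om_m$ cannot hold on a nonempty open set.

Suppose that it does. Multiplicities are upper semicontinuous, so after shrinking the set the three multiplicities are constant. Pick a domain $\Omega$ in this set whose boundary is not real analytic. Under an analytic deformation of $\Omega$ the three eigenvalues do not split. They are therefore analytic in the parameter, and every eigenfunction extends to an analytic family \cite{Ka}. Denote the frequencies by $\alpha_1+\alpha_2=\alpha_3$, choose real normalized eigenfunctions $f_1,f_2,f_3$, and let $(\varsigma_1,\varsigma_2,\varsigma_3)=(1,1,-1)$.

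\emph{First variation.} By Hadamard's formula \cite{He}, the derivative of $\alpha_p^2$ under a normal displacement $\beta$ is $\int_{\partial\Omega}(f_p'^2-\alpha_p^2f_p^2)\beta$. Here the prime denotes the arclength derivative. Since $\beta$ is arbitrary,
\begin{equation}\label{var1}
\sum_p\varsigma_p\big(\alpha_p^{-1}f_p'^2-\alpha_pf_p^2\big)=0\quad\text{on }\partial\Omega .
\end{equation}

\emph{Second variation.} Let $G$ be holomorphic near $\overline\Omega$, with complex derivative $g$, and put $h=2\re g$. The Neumann problem on the image of $\Omega$ under $z\mapsto z+sG(z)$ pulls back to
\[
-\Delta f(s)=\Lambda(s)\,(1+sh+s^2|g|^2)f(s),\qquad\partial_\nu f(s)=0 .
\]
Take $f(0)=f_p$ and $\Lambda(s)=\alpha_p^2+s\Lambda_1+s^2\Lambda_2+\dots$. Expanding in $s$ gives
\[
\Lambda_1=-\alpha_p^2\int_\Omega hf_p^2,\qquad\Lambda_2=-\alpha_p^2\int_\Omega|g|^2f_p^2+\frac{\Lambda_1^2}{\alpha_p^2}-\int_\Omega F\,\mathcal RF .
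\]
Here $F=(\Lambda_1+\alpha_p^2h)f_p$, and $\mathcal R$ is the reduced resolvent of $-\Delta$ at $\alpha_p^2$, which is compact.

Fix $x_0\in\partial\Omega$. Let $g$ be the multiple of $(z-z_*)^{-2}$ with unit $L^2(\Omega)$ norm, where $z_*\to x_0$ from outside. Then $|g|^2\rightharpoonup\delta_{x_0}$ as measures, and $g\rightharpoonup0$ in $L^2$. Hence $\Lambda_1\to0$ and $\Lambda_2\to-\alpha_p^2f_p(x_0)^2$. For each $z_*$ the coefficient of $s^2$ in the resonance relation vanishes. In the limit we obtain
\begin{equation}\label{var2}
\alpha_3f_3^2=\alpha_1f_1^2+\alpha_2f_2^2\quad\text{on }\partial\Omega .
\end{equation}

\emph{Contradiction.} Differentiate \eqref{var2} along the boundary. Where $f_3\ne0$, the Cauchy--Schwarz inequality gives $\alpha_3f_3'^2\le\alpha_1f_1'^2+\alpha_2f_2'^2$. On the other hand, \eqref{var1} and \eqref{var2} give
\[
\alpha_3f_3'^2=\frac{\alpha_3^2}{\alpha_1}f_1'^2+\frac{\alpha_3^2}{\alpha_2}f_2'^2 .
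\]
Since $\alpha_3>\alpha_1,\alpha_2$, we get $f_1'=0$ wherever $f_3\ne0$. Where $f_3=0$, \eqref{var2} gives $f_1=0$. Thus $(f_1^2)'=0$ everywhere, and $f_1$ is constant on $\partial\Omega$. By unique continuation this constant is not zero.

Subtracting the constant from $f_1$, we obtain a smooth solution of an analytic elliptic equation with zero Cauchy data and nonvanishing Laplacian on $\partial\Omega$. By the theorem of Kinderlehrer and Nirenberg \cite{KN}, $\partial\Omega$ is then analytic. This contradicts the choice of $\Omega$. \qed

\subsection{Proof of Theorem \ref{t:plane}}

We first show that the sound carries its energy away. Let $Z=(S,U)$ solve \eqref{wave} in $\R^2$ with data $(S^0,\nabla\Phi^0)$, where $S^0,\Phi^0\in C_c^\infty$. Such data approximate $Z^0$ in $L^2$, because the velocity component of $Z^0$ is curl free. The wave $Z(\tau)$ has compact support and bounded Sobolev norms, and it satisfies the standard decay estimate $\|Z(\tau)\|_{W^{1,\infty}}\le C(1+\tau)^{-1/2}$.

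As in \eqref{ac}, and because $\int v_{a^0}\cdot\nabla\Phi^0=0$, we have uniformly for $t\le T$
\[
\int_{\R^2}(\sigma,j)(t)\cdot Z(t/\ep)=\int_{\R^2}Z^0\cdot Z(0)+O(\ep^{1/2}L)+o(1).
\]
By \eqref{ju} we may replace $j$ by $j/|u|$. For $t\ge\ep^{1/2}$, a fixed disc $B_R$ contributes $O(\ep^{1/4}L^{1/2})$ to the left-hand side. Young's inequality then gives
\[
E_\ep(u_\ep(t);\R^2\setminus B_R)\ge\int_{\R^2}Z^0\cdot Z(0)-\tfrac12\|Z(0)\|_{L^2}^2-o(1).
\]
Letting $Z(0)\to Z^0$, we conclude that
\begin{equation}\label{inner}
E_\ep(u_\ep(t);B_R)\le W_\ep(a^0)+o(1)\quad\text{uniformly for }\ep^{1/2}\le t\le T .
\end{equation}

Now apply Section \ref{s:low} in a large disc $B_R$, with $a$ the solution of \eqref{K} in the plane. We mark the objects associated with this disc by $R$. Since $\sum d_l=0$, in complex notation
\[
\Psi^R_a(x)=\Psi_a(x)-\sum_ld_l\log|1-\bar a_lx/R^2| .
\]
So $V^R-V$ and $W^R-W$ are $O(R^{-2})$ on compact sets of configurations. The constants $C$ below do not depend on $R$.

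Pass to a subsequence along which $T_\ep\to T_0$, $\xi^\ep\to\xi$ uniformly, and $w_\ep\rightharpoonup w$ weakly-$*$ in $L^\infty_tL^2(B_R)$. By \eqref{energy} and \eqref{inner}, for $0<t<T_0$,
\[
\limsup_{\ep\to0}\|\Sb_\ep(t)\|_{L^1(B_R)}\le C\big(W(a^0)-W^R(\xi(t))\big)\le C|\xi(t)-a(t)|+CR^{-2},
\]
where we used $W(a^0)=W(a(t))$. In particular $\|w(t)\|_{L^2(B_R)}\le C$.

By \eqref{flat}, \eqref{L1} and \eqref{mass}, the field $w$ is both curl free and divergence free in $B_R$. The mean value property gives $|w|\le C/R$ on $B_{R/2}$. Passing to the limit in \eqref{motion}, we obtain
\[
|\dot\xi-V(\xi)|\le C|\xi-a|+C/R .
\]
Gronwall's lemma yields $|\xi-a|\le C/R$. For large $R$, \eqref{exit} forces $T_\ep=T$, and so the upper limit of the expression in \eqref{law}, computed on $B_R$, is at most $C/R$. The flat norm increases with the disc. Letting $R\to\infty$ completes the proof. \qed

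\begin{thebibliography}{99}

\bibitem{AP} R. Alicandro, M. Ponsiglione. Ginzburg--Landau functionals and renormalized energy: a revised $\Gamma$-convergence approach. \emph{J. Funct. Anal.} 266 (2014).

\bibitem{BBH} F. Bethuel, H. Brezis, F. H\'elein. \emph{Ginzburg--Landau Vortices}. Birkh\"auser, 1994.

\bibitem{BDS} F. Bethuel, R. Danchin, D. Smets. On the linear wave regime of the Gross--Pitaevskii equation. \emph{J. Anal. Math.} 110 (2010).

\bibitem{BJS} F. Bethuel, R. L. Jerrard, D. Smets. On the NLS dynamics for infinite energy vortex configurations on the plane. \emph{Rev. Mat. Iberoam.} 24 (2008).

\bibitem{BOS} F. Bethuel, G. Orlandi, D. Smets. Collisions and phase-vortex interactions in dissipative Ginzburg--Landau dynamics. \emph{Duke Math. J.} 130 (2005).

\bibitem{BG} H. Brezis, T. Gallou\"et. Nonlinear Schr\"odinger evolution equations. \emph{Nonlinear Anal.} 4 (1980).

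\bibitem{CJ} J. E. Colliander, R. L. Jerrard. Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation. \emph{Int. Math. Res. Not.} (1998).

\bibitem{DJM} M. del Pino, R. Juneman, M. Musso. Vortex dynamics for the Gross--Pitaevskii equation. Preprint, 2025.

\bibitem{FKNNS} E. Feireisl, O. Kreml, \v S. Ne\v casov\'a, J. Neustupa, J. Stebel. Incompressible limits of fluids excited by moving boundaries. \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem{Fe} A. L. Fetter. Vortices in an imperfect Bose gas. IV. Translational velocity. \emph{Phys. Rev.} 151 (1966).

\bibitem{Ge} P. G\'erard. The Cauchy problem for the Gross--Pitaevskii equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006).

\bibitem{He} D. Henry. \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}. Cambridge University Press, 2005.

\bibitem{JS1} R. L. Jerrard, D. Spirn. Refined Jacobian estimates for Ginzburg--Landau functionals. \emph{Indiana Univ. Math. J.} 56 (2007).

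\bibitem{JS2} R. L. Jerrard, D. Spirn. Refined Jacobian estimates and Gross--Pitaevsky vortex dynamics. \emph{Arch. Ration. Mech. Anal.} 190 (2008).

\bibitem{Ka} T. Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.

\bibitem{KN} D. Kinderlehrer, L. Nirenberg. Regularity in free boundary problems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 4 (1977).

\bibitem{KMNW} O. Kreml, V. M\'acha, \v S. Ne\v casov\'a, A. Wr\'oblewska-Kami\'nska. Low stratification of a heat-conducting fluid in time-dependent domain. arXiv preprint, 2018.

\bibitem{KS} M. Kurzke, D. Spirn. Quantitative equipartition of the Ginzburg--Landau energy with applications. \emph{Indiana Univ. Math. J.} 59 (2010).

\bibitem{LX} F.-H. Lin, J. X. Xin. On the incompressible fluid limit and the vortex motion law of the nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 200 (1999).

\bibitem{LM} P.-L. Lions, N. Masmoudi. Une approche locale de la limite incompressible. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 329 (1999).

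\bibitem{Ma} N. Masmoudi. Incompressible, inviscid limit of the compressible Navier--Stokes system. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001).

\bibitem{Neu} J. C. Neu. Vortices in complex scalar fields. \emph{Physica D} 43 (1990).

\bibitem{PS} Y. Privat, M. Sigalotti. The squares of the Laplacian--Dirichlet eigenfunctions are generically linearly independent. \emph{ESAIM Control Optim. Calc. Var.} 16 (2010).

\bibitem{Sch} S. Schochet. Fast singular limits of hyperbolic PDEs. \emph{J. Differential Equations} 114 (1994).

\end{thebibliography}
\end{document}
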